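# Bohr–Sommerfeld quantization of hyperkähler manifolds with arbitrary singular fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chan and Suen used the SYZ transform to identify the real and Kähler quantizations of semi-flat torus fibrations and of toric manifolds. We prove this identification for special Lagrangian fibrations of compact hyperkähler manifolds obtained by rotating a holomorphic Lagrangian fibration over $\mathbb P^n$. The dimension and the singular fibres are arbitrary. The number of Bohr–Sommerfeld fibres equals the Riemann–Roch number, each singular one counting exactly once. Near the large complex structure limit these fibres index a canonical, asymptotically orthogonal basis of holomorphic sections with Gaussian profile.

## 1. Introduction

The quantization problem asks for a canonical isomorphism between the holomorphic sections of a prequantum line bundle and the span of the Bohr–Sommerfeld fibres of a Lagrangian fibration. Tyurin [Ty] posed it for SYZ fibrations of Calabi–Yau manifolds.

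### Previous results

* **No singular fibres.** Andersen [A] proved equality of dimensions. Isomorphisms were constructed for abelian varieties in [BMN], and for semi-flat fibrations over compact complete bases by Chan and Suen [CS]. Yoshida [Yo] and Hattori–Yamashita [HY] treated more general nonsingular fibrations and almost complex structures.
* **Toric manifolds.** See [BFMN] and [CS].
* **SYZ fibrations with singular fibres.** The best results I know concern K3 surfaces with 24 nodal fibres. Tyurin [Ty] proved equality of dimensions there. Hattori [Ha] proved convergence of the quantum Hilbert spaces, and of the whole spectrum, using the gluing model of Gross–Wilson [GW].

The algebraic bases of [GHS] and [BL] are attached to degenerations rather than to the fibres of a Lagrangian fibration.

### The theorem

Let $(M,I,\Omega)$ be a compact irreducible holomorphic symplectic Kähler manifold of complex dimension $2n$, with Beauville–Bogomolov form $q_M$. Let $f:M\to B=\mathbb P^n$ be a holomorphic Lagrangian fibration, with fibres $F_x$. A smooth base is always $\mathbb P^n$ (Hwang, Greb–Lehn; see [HM]). The preprint [O], which we do not use, announces the same for normal bases of projective fibrations.

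Put $\omega=\operatorname{Re}\Omega$ and $dV=\omega^{2n}/(2n)!$. Let $(L,\nabla)$ be a Hermitian line bundle with curvature $-i\omega$.

Fix a Ricci-flat Kähler form $\kappa$ with $\kappa^{2n}=\omega^{2n}$. For $0<t\le1$, let $\eta_t$ be the Ricci-flat Kähler form in the class
$$t[\kappa]+c_0(t^{-1}-t)[f^*\omega_{FS}],\qquad c_0=\frac{q_M(\kappa)}{2q_M(\kappa,f^*\omega_{FS})},$$
and let $g_t$ be its metric. Then $\eta_t^{2n}=\omega^{2n}$, and $\omega=g_t(J_t\cdot,\cdot)$ defines a complex structure $J_t$ for which $f$ is special Lagrangian. The limit $t\to0$ is the large complex structure limit of [GW, GTZ]. The Kähler quantization is
$$\mathcal H_t=H^0((M,J_t),L).$$

For $b\in B$, let $\Gamma_b$ be the space of continuous sections of $L|_{F_b}$ that are parallel on the smooth locus of the reduced fibre. It has dimension at most one. Put $BS=\{b:\Gamma_b\ne0\}$, and choose unit sections $e_b\in\Gamma_b$ for $b\in BS$. Define
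$$R_t:\mathcal H_t\to\prod_{b\in BS}\Gamma_b,\qquad (R_ts)_b=\frac{\int_{F_b}\langle s,e_b\rangle\,\eta_t^n}{\int_{F_b}\eta_t^n}\;e_b ,$$
where components of $F_b$ are counted with multiplicity. This map does not depend on the choice of the $e_b$.

In the semi-flat case the same formula gives the inverse of the Chan–Suen isomorphism. Indeed, their theta function for $b$ has zero-frequency Fourier coefficient $1$ on $F_b$ and $0$ on the other Bohr–Sommerfeld fibres.

**Theorem 1.** *With no assumption on the singular fibres, the following hold.*

**(a)** *The set $BS$ is finite, and $\#BS=\dim\mathcal H_t=\chi(L)$ for every $t$.*

**(b)** *The map $R_t$ is an isomorphism for all sufficiently small $t$, and in fact for all but finitely many $t\in(0,1]$.*

**(c)** *Near each $b\in BS$ the special Kähler metric has a canonical Hölder potential $K_b$, which vanishes at $b$ and is positive elsewhere. Let $\rho_b$ be a cutoff with small support, equal to $1$ near $b$. As $t\to0$, the sections $\theta_b^t=R_t^{-1}e_b$ satisfy*
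$$\sup_{F_b}|\theta_b^t-e_b|\to0,\qquad \sup_M\Big|\,|\theta_b^t|-(\rho_be^{-K_b/t})\circ f\,\Big|\to0 .$$
*The sections $\theta_b^t/\|\theta_b^t\|_{L^2}$ are asymptotically orthonormal, and $f_*(|\theta_b^t|^2dV)/\|\theta^t_b\|_{L^2}^2\to\delta_b$.*

Replacing $\Omega$ by $k\Omega$ gives the theorem for $L^k$. For example, on a manifold of $K3^{[n]}$ type, [EGL] then shows that there are exactly $\binom{k^2q_M(L)/2+n+1}{n}$ Bohr–Sommerfeld fibres of level $k$. Part (a) also applies to the special Lagrangian fibrations of [EM] whenever their base is smooth.

To my knowledge, all three parts are new for $n\ge2$, and (b) and (c) are new for K3 surfaces with non-nodal singular fibres. We need neither a section of $f$ nor projectivity of $(M,I)$. The theorem concerns different manifolds from those of [CS], so it does not imply their results. We do not prove convergence of the higher spectrum.

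### Method

We use no local model of a singular fibre. Instead we measure the failure of $g_t$ to be semi-flat by a closed positive $(1,1)$-form on the base, whose total mass is $O(t)$. This implies that every fibre collapses (Proposition 7). It also controls the error in the Witten equation satisfied by the fibrewise Fourier coefficients of a holomorphic section.

The Fourier–Witten picture is that of [CS]. Pairing with parallel sections on Lagrangians goes back at least to [BPU]. Estimating distances from potentials follows an idea of Y. Li [Li]. The use of definability for torus coordinates is in the spirit of [PS].

## 2. Preliminaries

Constants $c,C>0$ are independent of $t$. They may depend on $b$ once $b$ is fixed. Unmarked norms $\|\cdot\|$ of sections are $L^2$ norms.

We use the following standard results.

* All fibres have pure dimension $n$, the form $\Omega$ vanishes on their smooth loci, and the smooth fibres are tori (Matsushita; see [HM]). The map $f$ is locally projective [Ca].
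* Subanalytic maps are subanalytically trivial over the pieces of a finite partition (Hardt). The structure $\mathbb R_{\rm an,exp}$ is o-minimal [DM], and parameter integrals of globally subanalytic functions are definable in it [CM]. By the Cauchy–Crofton formula, a definable family of $k$-dimensional subsets of $M$ has bounded $k$-volume.
* For a fixed Kähler form on a compact manifold, the quasi-plurisubharmonic (quasi-psh) functions with $\sup u=0$ satisfy Skoda's estimate $\int e^{-cu}\le C$. The same holds locally for compact families of psh functions. For this and the other pluripotential theory we use, see [De, GZ].

Let $P_t$ be the orthogonal projection onto $\mathcal H_t$. Since $g_t$ is Ricci-flat, the Bochner–Kodaira formula gives $\dim\mathcal H_t=\chi(L)$ and, for smooth sections $\sigma$,
$$2\|\sigma-P_t\sigma\|^2\le\|\nabla\sigma\|_{g_t}^2-2n\|\sigma\|^2. \tag{1}$$
The Bochner formula and the maximum principle for $|\nabla s|^2+C|s|^2$ give
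$$\sup|\nabla s|_{g_t}\le C\sup|s|\qquad(s\in\mathcal H_t). \tag{2}$$
Ricci-flat Kähler metrics in bounded classes have bounded diameter [To]. Hence $\operatorname{diam}(M,g_t)\le Ct^{-1/2}$.

### The special Kähler metric

Let $D=\{s_D=0\}$ be a hypersurface containing the critical values of $f$. Scale $s_D$ so that $\ell=-\log|s_D|\ge2$. Put $B^\circ=B\setminus D$ and $M^\circ=f^{-1}(B^\circ)$.

Locally on $B^\circ$, the period lattice of $f$ consists of closed holomorphic 1-forms. Translation by their real combinations gives an action of $\mathbb T=H_1(F,\mathbb R/\mathbb Z)$. It is simply transitive on fibres and preserves $I$ and $\Omega$. Let $\operatorname{Av}$ denote averaging over $\mathbb T$. This is globally defined on $M^\circ$ and commutes with $\partial$ and $\bar\partial$.

On a smooth fibre $F$, let $(g_F,\omega_F)$ be the flat Kähler metric in the class $[\kappa|_F]$, and put $V=\int_F\kappa^n$. We represent $H^1(F,\mathbb C)$ by invariant forms. Their pointwise $g_F$-norm is the *Hodge norm*.

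Contraction with any lift of $v$ defines an isomorphism
$$\Phi:T_xB\to H^1(F_x,\mathbb R),\qquad\Phi(v)=\iota_v\omega|_{F_x}.$$
The special Kähler metric $(g_B,\omega_B)$ of [Fr] is given by $|v|=|\Phi(v)|$. Action–angle coordinates show that $f_*dV$ is a constant multiple of $\omega_B^n$.

**Lemma 2.** *On $B^\circ$ we have $\omega_B=f_*(\kappa^{n+1})/((n+1)V)$. This current on $B$ has class $c_0[\omega_{FS}]$, dominates $c\,\omega_{FS}$, and has $C^{0,a}$ local potentials for some $a\in(0,1)$. Moreover, for the fixed metrics $\kappa$ and $\omega_{FS}$,*
$$\operatorname{dist}(p,F_x)\le C\operatorname{dist}(f(p),x)^a. \tag{3}$$

*Proof.* Let $v^\perp$ be the $g_1$-orthogonal lift of $v$. Then $J_1v^\perp$ is tangent to $F$, so
$$f_*(\kappa^{n+1})(v,Iv)=(n+1)\int_F|v^\perp|^2\kappa^n=(n+1)\int_F|\Phi(v)|_{\kappa|_F}^2\,\kappa^n .$$
The last integral depends only on $[\kappa|_F]$, because $\Phi(v)$ is the real part of a holomorphic 1-form. This proves the formula. The class is found by comparing the coefficients of $y^{n-1}$ and $y^n$ in Fujiki's relation for $\kappa+yf^*\omega_{FS}$. The lower bound follows from $\kappa\ge cf^*\omega_{FS}$.

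Near a point of $M$, choose generic linear coordinates $w_1,\dots,w_{2n}$. For each set $\Lambda$ of $n$ indices, $(f,w_\Lambda)$ is a finite branched covering of a neighbourhood onto a product $U\times W$. Its fibres vary Hölder continuously, as roots of monic polynomials do. By compactness this gives (3).

Locally,
$$\kappa^{n+1}\le C\sum_\Lambda i\partial\bar\partial|w|^2\wedge d\mathrm{vol}(w_\Lambda).$$
The direct image of each summand is $i\partial\bar\partial$ of the Hölder function
$$x\mapsto\int_W\ \sum_{(f,w_\Lambda)^{-1}(x,y)}|w|^2\ d\mathrm{vol}(y).$$
So $\omega_B$ has mass $O(r^{2n-2+a})$ on balls of radius $r$. The Riesz representation then shows that its potentials are $C^{0,a}$. ∎

### Charts

A *chart* is a holomorphic map $\pi$ from a neighbourhood of the closed unit polydisc in $\mathbb C^n$ to $B$, with a divisor $E=\{z_1\cdots z_r=0\}\supset\pi^{-1}(D)$. We require the local monodromies $\exp N_j$ on $H^1$ to be unipotent. Passing to the level-3 cover and resolving, we can cover $B$ by finitely many charts with $E=\pi^{-1}(D)$; see [Sc] for the monodromy theorem.

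The *sector* is the complement of $E$, with arguments taken in $[0,2\pi)$. We fix a flat integral basis over it and put $\ell(z)=2+\sum_{j\le r}|\log|z_j||$. Two estimates hold.

**(H1)** In this basis, the Hodge metric and its inverse are bounded by $C\ell(z)^C$.

**(H2)** The Hodge operator norm $\|N_j\|$ tends to $0$ uniformly as $z_j\to0$.

To see these, apply the Schwarz lemma to the period map into Siegel space. It bounds the logarithmic derivative of the Hodge metric by the Poincaré metric, which gives (H1). It also gives $\|\exp N_j\|\le1+o(1)$. In a unitary basis making $\exp N_j$ triangular, its diagonal entries are $1$, so all other entries are $o(1)$. This is (H2).

It follows that
$$\operatorname{diam}(F_x,g_F)\le C\ell(x)^C,\qquad \omega_B\le C|s_D|^{-2n}\omega_{FS}. \tag{4}$$
The first bound comes from (H1). For the second, the Hodge metric is comparable to a constant one on the ball of radius $c|s_D(x)|$ about $x$. Apply the mean value inequality there to the holomorphic sections $[\iota_{\partial/\partial x_j}\Omega]$, and use that $\omega_B$ has finite mass.

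## 3. The defect form

By Lemma 2 we can write
$$\eta_t=t\kappa+(t^{-1}-t)f^*\omega_B+i\partial\bar\partial\chi_t, \tag{5}$$
where $\chi_t$ is continuous on $M$ and smooth on $M^\circ$.

Call a vector *horizontal* if it is $\operatorname{Av}(\kappa)$-orthogonal to the fibre. Let $\tilde v$ be the horizontal lift of $v$; it is $\mathbb T$-invariant. Define a $(1,1)$-form on $B^\circ$ by
$$\gamma_t(v,v')=\operatorname{Av}(\eta_t)(\tilde v,\tilde v')-t^{-1}\omega_B(v,v').$$
Averaging (5) gives
$$\gamma_t=t\gamma_1+i\partial\bar\partial\operatorname{Av}(\chi_t).$$
Also, $\gamma_1+\omega_B$ is a constant multiple of $f_*(\operatorname{Av}(\kappa)^{n+1})$. So $\gamma_t$ is closed.

**Lemma 3.** *Let $w$ be the invariant vector field on $F_x$ with $t\,g_F(w,\cdot)=\Phi(v)$. Then*
$$\gamma_t(v,Iv)=\operatorname{Av}|J_t\tilde v-w|_{g_t}^2 .$$
*In particular $\gamma_t\ge0$.*

*Proof.* The average of $\eta_t|_F$ is its invariant representative $t\omega_F$. Therefore $\operatorname{Av}|w|_{g_t}^2=t^{-1}|v|^2$. Next, $g_t(J_t\tilde v,w)=\omega(\tilde v,w)=t^{-1}|v|^2$. Finally, $\operatorname{Av}|J_t\tilde v|_{g_t}^2=t^{-1}|v|^2+\gamma_t(v,Iv)$. Expand the square. ∎

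**Lemma 4.** *The form $\gamma_1$ has finite mass on $B^\circ$.*

*Proof.* Work over a small closed ball in $B$, over which $f$ is a family of subvarieties of a fixed projective space. The sets $\{w_\Lambda=\text{const}\}$ from Lemma 2 are finite multisections. Up to a null set, the ball is therefore a finite union of open subanalytic sets $W\subset B^\circ$, over each of which $f$ is subanalytically trivial and has a subanalytic holomorphic section $o$.

Take $o$ as the origin of the fibres. Fibrewise addition is then subanalytic. Indeed, by rigidity it is the unique morphism $F\times F\to F$ with two-sided identity $o$, and its graph has bounded degree. So the graph is defined by a first-order formula, quantifying over the coefficients of polynomials of bounded degree.

Choose subanalytic families of loops forming a basis of $H_1(F_x,\mathbb Z)$, and of paths $c_p$ from $o(f(p))$ to $p$ inside the fibre. Let $\Theta(p)\in\mathbb R^{2n}$ be the coordinates of the vector $(\int_{c_p}\iota_{\partial/\partial x_j}\Omega)_j$ in the basis of period vectors. The function $\Theta$ is definable in $\mathbb R_{\rm an,exp}$.

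The function $\Theta(2p)-2\Theta(p)$ is definable and takes values in $\mathbb Z^{2n}$. So it takes finitely many values, bounded by some $C$. On each individual fibre $\Theta$ is bounded, since the paths have bounded length. Thus
$$2\sup_F|\Theta|\le\sup_F|\Theta|+C,$$
and $|\Theta|\le C$ on all of $f^{-1}(W)$.

The images of the holomorphic sections $o+y$, for $y\in\mathbb T$, are the sets $\{\Theta\in y+\mathbb Z^{2n}\}$. As $\Theta$ is bounded, they form a definable family, so their volumes are bounded. The horizontal lift is the shortest lift, which gives
$$\gamma_1\le o^*\operatorname{Av}(\kappa)=\int_{\mathbb T}(o+y)^*\kappa\,dy.$$
Since $f^*\omega_{FS}\le C\kappa$, we conclude that
$$\int_W\gamma_1\wedge\omega_{FS}^{n-1}\le C\sup_y\int_W(o+y)^*\kappa^n<\infty .\qquad∎$$

By the Skoda–El Mir theorem, $\gamma_1$ extends to a closed positive current $c_1\omega_{FS}+i\partial\bar\partial u_1$ on $B$, with $\sup u_1=0$. The function $u_t=u_1+\operatorname{Av}(\chi_t)/t$ is bounded above. By Lemma 3 it extends to a $c_1\omega_{FS}$-psh function on $B$. Fix the additive constant in $\chi_t$ so that
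$$\gamma_t=t\,(c_1\omega_{FS}+i\partial\bar\partial u_t),\qquad\sup u_t=0. \tag{6}$$
Skoda's estimate now applies to $u_t$ and to $u_t\circ f$, uniformly in $t$.

We will also use the following observation.

**(∗)** Let $\vartheta$ be a primitive of $\omega$ over an open set or a path in $B^\circ$, whose restriction to each fibre is invariant. Then $\vartheta(\tilde v)$ is constant on each fibre.

Indeed, let $X$ be a generator of $\mathbb T$. The function $X(\vartheta(\tilde v))=\tilde v(\vartheta(X))-\omega(\tilde v,X)$ is constant on the fibre and has mean zero.

## 4. All fibres collapse

**Proposition 5.** *For each $\varepsilon>0$ and all small $t$, we have $|\chi_t|\le t^{1-\varepsilon}$ and $\eta_t\le\exp(t^{-\varepsilon})\,\kappa$.*

*Proof.* On each smooth fibre write $\eta_t|_F=t(\omega_F+i\partial\bar\partial\psi_t)$, with $\operatorname{Av}\psi_t=0$. Then on $M^\circ$,
$$\chi_t/t=(u_t-u_1)\circ f+\psi_t-\psi_1 .$$

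For every finite $q$ we claim that
$$(\operatorname{Av}|\psi_t|^q)^{1/q}\le C_q\operatorname{diam}(F,g_F)^2.$$
Rescale the diameter to $1$ and lift $\psi_t$ to $\mathbb C^n$, with a maximum at $0$. The local Skoda estimate bounds $\int_{B_2}|\psi_t-\sup\psi_t|^q$. Every unit ball has a lattice translate inside $B_2$. Averaging over the centres of unit balls bounds the mean over the torus, which proves the claim.

All powers of $\ell\circ f$ are integrable. So (4) and (6) give
$$\|\chi_t\|_{L^q(M)}\le C_qt .$$

*Upper bound.* Fix $N\ge2/a$. On a coordinate ball of radius $t^N$, the local potentials of the first two terms of (5) oscillate by $O(t)$. The sub-mean value inequality gives $\chi_t\le C_qt^{1-4nN/q}$.

*Lower bound.* By (5), in the sense of distributions,
$$\operatorname{tr}_{\eta_t}i\partial\bar\partial\chi_t\le2n-t\operatorname{tr}_{\eta_t}\kappa. \tag{7}$$
So $\chi_t\ge e^{t\Delta}\chi_t-Ct$, where $e^{t\Delta}$ is the heat semigroup of $g_t$. By the diameter bound and Bishop–Gromov, balls of radius $\sqrt t$ have volume at least $ct^{4n}$. By the Li–Yau estimate, the heat kernel at time $t$ is then at most $Ct^{-4n}$. Hölder's inequality gives $\chi_t\ge-C_qt^{1-4n/q}$. Taking $q$ large proves the first assertion.

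*Metric bound.* The Chern–Lu inequality reads
$$\operatorname{tr}_{\eta_t}i\partial\bar\partial\log\operatorname{tr}_{\eta_t}\kappa\ge-A\operatorname{tr}_{\eta_t}\kappa,$$
with $A$ depending only on $\kappa$. By (7), the continuous function $Q=\log\operatorname{tr}_{\eta_t}\kappa-(A+1)\chi_t/t$ satisfies
$$\operatorname{tr}_{\eta_t}i\partial\bar\partial Q\ge\operatorname{tr}_{\eta_t}\kappa-C/t.$$
It cannot be strictly subharmonic near a maximum point, so $\operatorname{tr}_{\eta_t}\kappa\le C/t$ at such a point. Hence $\operatorname{tr}_{\eta_t}\kappa\le Ct^{-1}\exp(Ct^{-\varepsilon})$ everywhere. Since $\eta_t^{2n}=\kappa^{2n}$ and $\varepsilon$ is arbitrary, the second assertion follows. ∎

**Lemma 6.** *Fix $\varepsilon,N>0$. Let $\Psi:B_4\subset\mathbb C^m\to M$ be holomorphic, with $|d\Psi|_\kappa\le t^{-N}$ and $\int_{B_3}\operatorname{tr}\Psi^*\eta_t\le Ct^{1-\varepsilon}$. Let $u$ be a Lipschitz function with $|du(v)|\le|d\Psi(v)|_{g_t}$. Then $\operatorname{osc}_{B_1}u=O(t^{1/2-2\varepsilon})$.*

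*Proof.* Let $y\in B_1$ and $r\le2$. Lelong monotonicity for the closed positive form $\Psi^*\eta_t$ bounds the mean of $r^2|du|^2$ on $B(y,r)$ by $Ct^{1-\varepsilon}$.

By the Poincaré inequality, the means of $u$ on $B(y,r)$ and $B(y,r/2)$ differ by $O(t^{(1-\varepsilon)/2})$. The same holds for $B_3$ and $B(y,2)$.

Proposition 5 gives $|du|\le Ct^{-N}\exp(t^{-\varepsilon})$. So after $O(t^{-\varepsilon})$ halvings of the radius, the mean is within $t$ of $u(y)$. Sum the differences. ∎

**Proposition 7.** *There is $N_0$ such that, for each $\varepsilon>0$ and all small $t$,*
$$\operatorname{dist}(f(p),f(p'))\le t^{N_0}\quad\Longrightarrow\quad d_{g_t}(p,p')\le t^{1/2-\varepsilon}.$$
*In particular, every fibre has diameter at most $t^{1/2-\varepsilon}$ in $(M,g_t)$.*

*Proof.* We apply Lemma 6 to a distance function in two situations.

First, take a rescaled coordinate ball of radius $t^N$, with $N\ge2/a$. By Proposition 5, $\eta_t$ has a potential with oscillation $O(t^{1-\varepsilon})$ there. This gives the required mass bound. So such balls have $g_t$-diameter $O(t^{1/2-2\varepsilon})$.

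Second, take a fibre $F_x$ with $\ell(x)=O(\log(1/t))$. Let $\Psi$ be its flat universal covering, rescaled by $\delta=\operatorname{diam}(F_x,g_F)$. The function $\operatorname{tr}\Psi^*\eta_t$ is periodic, with mean $O(t\delta^2)$ and with a fundamental domain in $\overline{B_1}$. Hence its integral over $B_3$ is $O(t\delta^2)$, which is $O(t^{1-\varepsilon})$ by (4).

A $g_F$-unit invariant vector field is $\omega$-dual to the pullback of a $g_B$-unit covector. By (4), its $\kappa$-norm is at most $C|s_D(x)|^{-n}$. So Lemma 6 applies, and $F_x$ has $g_t$-diameter $O(t^{1/2-2\varepsilon})$.

Now take $N_0>N/a$. Since $e^{c\ell}$ is integrable, there is a point $x$ within $t^{N_0}$ of $f(p)$ with $\ell(x)=O(\log(1/t))$. By (3), both $p$ and $p'$ lie within $o(t^N)$ of $F_x$. Combine the two estimates. ∎

**Lemma 8.** *Fix $b\in B$. For small $t$ and $s\in\mathcal H_t$ with $\sup|s|\le1$, the restriction $s|_{F_b}$ is uniformly within $Ct^{1/3}$ of $(R_ts)_b$ if $b\in BS$, and of $0$ otherwise.*

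*Proof.* Let $\varpi:\tilde F\to F_b$ be the disjoint union of projective resolutions of the components. The bundle $\varpi^*L$ is flat. The form $\varpi^*\eta_t$ is cohomologous to $t\varpi^*\kappa$, so it has mass $O(t)$.

Cover $\tilde F$ by finitely many coordinate balls with parallel frames. By (2) and Lemma 6, on each ball $s$ is within $Ct^{1/3}$ of a parallel section.

Tuples of parallel sections on these balls form a finite-dimensional space. The subspace $\Gamma_b$ is cut out by the linear conditions that values agree at points with the same image in $F_b$. Finitely many of these conditions suffice, and our tuple satisfies them up to $Ct^{1/3}$. So $s|_{F_b}$ is within $Ct^{1/3}$ of an element of $\Gamma_b$. Averaging over $F_b$ gives the statement. ∎

## 5. The potential near an arbitrary fibre

Fix any $b\in B$ and a small ball $U$ about it. Put $U^\circ=U\setminus D$, and write $|x|$ for the distance to $b$.

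The fibre $F_b$ is a deformation retract of a neighbourhood $\mathcal N\supset f^{-1}(\overline U)$. Subanalytic chains in $F_b$ lift piecewise to $\tilde F$, so $\Omega$ integrates to zero over them. Hence $\Omega=d\alpha$ on $\mathcal N$ for a smooth complex 1-form $\alpha$. After subtracting a closed form, we may assume that $\alpha$ has zero periods on subanalytic cycles in $F_b$. This determines $\alpha$ up to an exact form.

The connection $\nabla^0=\nabla+i\operatorname{Re}\alpha$ on $L|_{\mathcal N}$ is flat. It is trivial if $b\in BS$.

For $x\in U^\circ$ put
$$\nu(x)=[\alpha|_{F_x}]\in H^1(F_x,\mathbb C),\qquad\xi=\operatorname{Re}\nu,\qquad K=K_b=\tfrac14\big(|\nu^{1,0}|^2-|\nu^{0,1}|^2\big).$$
In a flat basis, $\partial_v\nu=[\iota_v\Omega]\in H^{1,0}$. Thus $\nu$ is holomorphic and $|\partial_v\nu|^2=2|v|^2$. The indefinite Hermitian form defining $K$ is flat, so
$$i\partial\bar\partial K=\omega_B,\qquad dK(v)=\tfrac12\operatorname{Re}\langle\partial_v\nu,\nu^{1,0}\rangle=\langle\operatorname{Re}\nu^{1,0},\Phi(v)\rangle. \tag{8}$$

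**Lemma 9.** *After shrinking $U$, the following hold.*

1. *We have $|\nu|\le C\ell^C$ on $U^\circ$. The function $K$ extends to a $C^{0,a}$ potential of $\omega_B$ on $U$, with $K(b)=0$.*
2. *There are a proper surjective generically finite map $\pi:Y\to U$ from a manifold and a divisor $E\subset Y$ with the following property. Each point of $\pi^{-1}(b)$ is the centre of a chart for $E$, in which the maximal ideal of $b$ pulls back to a principal monomial ideal and*
$$\nu=\exp\Big(\sum_j\frac{\log z_j}{2\pi i}N_j\Big)\,z_1^{k_1}\cdots z_r^{k_r}\,w(z). \tag{9}$$
*Here $w$ is holomorphic and nowhere zero, and $k_j>0$ exactly when $\pi$ maps $\{z_j=0\}$ to $b$. The periods of $\nu$ tend to $0$ as $z\to0$ in the sector.*

*Proof.* Consider first any chart over $U$. By Hardt triviality, the flat basis over the sector is represented by finitely many subanalytic families of cycles. These have bounded length, so the periods of $\nu$ are bounded. With (H1), this gives $|\nu|\le C\ell^C$.

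The vector
$$\tilde\nu=\exp\Big(-\sum_j\frac{\log z_j}{2\pi i}N_j\Big)\nu$$
is single-valued with logarithmic growth, so it is holomorphic across $E$. Boundedness of $\nu$ forces $N_j\tilde\nu$ to be divisible by $z_j$. Expanding the exponential, we find that $\nu\to\tilde\nu(0)$ as $z\to0$ in the sector.

Suppose $\pi(0)=b$. Follow a subanalytic family of cycles $c(\tau)$ over the ray $z=(\tau,\dots,\tau)$. Over $(0,\tau]$ it sweeps out a subanalytic 2-chain whose area tends to $0$ with $\tau$. The boundary of this chain is $c(\tau)$ minus a cycle in $F_b$. Stokes' theorem gives $\int_{c(\tau)}\alpha\to0$. So $\tilde\nu(0)=0$. Recentring the chart shows that $\tilde\nu$ vanishes on $\pi^{-1}(b)$.

Since the periods are bounded, so is $K$. It differs from a Hölder potential of $\omega_B$ by a bounded pluriharmonic function on $U^\circ$, which extends across $D$. The limit just computed gives $K(b)=0$. This proves part 1.

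On the resolved level-3 cover, the vectors $\tilde\nu$ are the local expressions of a holomorphic section of the Deligne extension. For unipotent monodromy, this extension commutes with further blow-ups. Principalize the ideal of this section together with the ideals of $b$ and $D$. This gives (9), and $k_j>0$ whenever $\{z_j=0\}$ lies over $b$.

Conversely, if $k_j>0$, then $K\circ\pi=0$ on $\{z_j=0\}$. By Lemma 2, $K$ is strictly psh. So $\pi$ is constant on this divisor, and its value is $b$. ∎

**Proposition 10.** *There is $A$ such that $K\ge|x|^A$ near $b$. Moreover, $|\nu^{0,1}|^2=o(K)$ as $x\to b$ in $U^\circ$. Consequently*
$$|\xi|^2\sim|dK|^2\sim2K,\qquad\langle\xi,\Phi(v)\rangle=dK(v)+o(K^{1/2})|v| . \tag{10}$$

*Proof.* Cover $\pi^{-1}(b)$ by finitely many of the charts above. From (9) and (H1),
$$|\nu|\ge c|z^k|\,\ell(z)^{-C},\qquad|z_j\partial_j\nu-k_j\nu|\le\big(\|N_j\|+C|z_j|\,\ell(z)^C\big)|\nu|. \tag{11}$$
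For $x=\pi(z)$, the distance $|x|$ is comparable to a monomial in the same variables as $z^k$. So there is $A_0$ with
$$|z^k|\ge c|x|^{A_0},\qquad\min_{k_j>0}|z_j|\le C|x|^{1/A_0}. \tag{12}$$

Let $h\not\equiv0$ be a holomorphic function near $b$ that vanishes on $\pi(E)$. Fix $N$, and first let $x\to b$ subject to $|h(x)|\ge|x|^N$. Then $\ell(z)=O(\log(1/|x|))$. Apply (11) and (H2) with the index $j$ attaining the minimum in (12). Since $\partial_j\nu$ has type $(1,0)$, we obtain
$$|\nu^{0,1}|=o(|\nu|),\qquad K\ge|x|^{2A_0+1}\ \text{ eventually}. \tag{13}$$
The exponent here does not depend on $N$.

Now let $x\to b$ arbitrarily, and fix $N'>(2A_0+1)/a$. By Weierstrass preparation, $h$ is a unit times a monic polynomial of some degree $d$ in one linear coordinate. So in that coordinate direction there is a circle centred at $x$, of radius between $|x|^{N'}$ and $2|x|^{N'}$, on which $|h|\ge c|x|^{dN'}$.

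The estimates (13) hold on this circle. By Hölder continuity, $K$ equals $(1+o(1))K(x)$ on it. This proves the lower bound for $K(x)$.

The bundle $H^1/H^{1,0}$ is Griffiths seminegative, so $\log|\nu^{0,1}|$ is psh on $U^\circ$. It is at most $C\log\ell+C$. For a local equation $s_D$ and any $\delta>0$, the function $\log|\nu^{0,1}|+\delta\log|s_D|$ is therefore bounded above and extends as a psh function. Apply the maximum principle on the disc bounded by our circle, and let $\delta\to0$. This gives $|\nu^{0,1}(x)|^2=o(K(x))$. Finally, (10) follows from (8). ∎

Shrink $U$ so that $K>0$ on $\overline U\setminus\{b\}$ and $|\xi|^2+|dK|^2\le CK$ on $U^\circ$. Let $\rho=\rho_b\in C_c^\infty(U,[0,1])$ equal $1$ near $b$.

## 6. Each Bohr–Sommerfeld fibre carries a state

In this section $b\in BS$. Put $Z=\Phi^{-1}\xi$.

**Lemma 11.** *Over $f^{-1}(U^\circ)$ there is a unit section $e$ with $\nabla e=-i(\iota_{\tilde Z}\omega)\,e$.*

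*Proof.* Since $\nabla^0$ is trivial, it suffices to show that $\iota_{\tilde Z}\omega-\operatorname{Re}\alpha$ is exact.

Add an exact form to $\operatorname{Re}\alpha$ to obtain a form $\vartheta$ whose restriction to each fibre is the invariant form $\xi$. By (∗), $\vartheta(\tilde v)=\beta(v)$ for a 1-form $\beta$ on $U^\circ$. We show that $\beta$ is exact.

The closed form $\kappa'=\kappa-i\partial\bar\partial\psi_1$ restricts to $\omega_F$ on the fibres, and $\operatorname{Av}\kappa'=\operatorname{Av}\kappa$. So $\iota_{\tilde v}\kappa'|_F$ has average zero, and
$$V\beta=f_*(\vartheta\wedge\operatorname{Av}(\kappa)^n)=f_*(\vartheta\wedge\kappa'^n).$$
Write $\kappa'^n=\kappa^n+i\partial\bar\partial G$, with $G$ a real $(n-1,n-1)$-form on $M^\circ$. Modulo exact forms, $V\beta$ is the real part of
$$f_*(\alpha\wedge\kappa^n)+if_*(\Omega\wedge\bar\partial G).$$

The second term is $i\bar\partial f_*(\Omega\wedge G)$. It vanishes because $\Omega|_F=0$.

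The first term is a current on the whole ball $U$, with differential $f_*(\Omega\wedge\kappa^n)$. This differential is a closed $(2,0)$-current on $\mathbb P^n$, hence a holomorphic 2-form, hence zero. So the first term is exact on $U$.

Thus $\beta$ is exact. Subtracting $f^*\beta$, we may assume that $\vartheta$ vanishes on horizontal vectors. The horizontal spaces are Lagrangian, because
$$V\omega(\tilde v,\tilde v')=f_*(\omega\wedge\operatorname{Av}(\kappa)^n)(v,v')=V\,d\beta(v,v')=0.$$
So $\vartheta$ and $\iota_{\tilde Z}\omega$ agree on both horizontal and vertical vectors. ∎

**Lemma 12.** *Let $(S,m)$ be either $(1,n)$ or $(\gamma_t/t,\,n-1)$, and put*
$$\mathcal L_S(\lambda)=\int_{U^\circ}\rho^2e^{-\lambda K}\,S\wedge\omega_B^m .$$
*As $\lambda\to\infty$, we have $\mathcal L_S(\lambda)\le\lambda^{-m+o(1)}$ uniformly in $t$. For $S=1$ we also have $-\lambda\mathcal L_1'/\mathcal L_1\to n$.*

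*Proof.* The case $m=0$ follows from (6). Otherwise put $T=S\wedge\omega_B^{m-1}$. By Bedford–Taylor theory and (6), $T$ extends to a closed positive current on $B$, and $\int T\wedge\omega_B\le C$.

Choose a smooth convex nondecreasing function $\zeta$ with $\zeta=0$ on $(-\infty,-1]$ and $\zeta(0)=1$. The cutoffs $\zeta_j=\zeta(-\ell/j)$ vanish near $D$ and tend to $1$ on $B^\circ$. They satisfy $i\partial\bar\partial\zeta_j\ge-C\omega_{FS}/j$. Hence
$$\int i\partial\zeta_j\wedge\bar\partial\zeta_j\wedge T=-\int\zeta_j\,i\partial\bar\partial\zeta_j\wedge T\le C/j. \tag{14}$$
Since $|dK|$ and $|d\rho|$ are bounded for $g_B$, (14) and the Cauchy–Schwarz inequality justify integration by parts on $U^\circ$. We get
$$\mathcal L_S(\lambda)=\lambda\int_{U^\circ}\rho^2e^{-\lambda K}\,i\partial K\wedge\bar\partial K\wedge T+O(e^{-c\lambda}).$$

Where $dK\ne0$, the rank-one form $\omega'=2|dK|^{-2}\,i\partial K\wedge\bar\partial K$ satisfies $\omega'\le\omega_B$. Expanding $(\omega_B-\omega')^m\wedge S\ge0$ gives
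$$m\,i\partial K\wedge\bar\partial K\wedge T\le\tfrac12|dK|^2\,\omega_B\wedge T,$$
with equality if $S=1$. By (10), for each $\varepsilon>0$,
$$m\mathcal L_S\le-(1+\varepsilon)\lambda\mathcal L_S'+O_\varepsilon(e^{-c_\varepsilon\lambda}).$$
Integrating gives $\mathcal L_S\le C_\varepsilon\lambda^{-m/(1+\varepsilon)}$.

For $S=1$, the reverse differential inequality also holds, with $1-\varepsilon$ in place of $1+\varepsilon$. Hölder continuity of $K$ gives $\mathcal L_1\ge c\lambda^{-C}$, so the exponential errors are negligible. This proves the last assertion. ∎

Define $\sigma_b=\rho e^{-K/t}e$. It is the SYZ transform of a Gaussian on one sheet of the path space of [CS]. Lemma 12 gives $\mathcal L_1(\lambda)=\lambda^{-n+o(1)}$ and $\mathcal L_1(\lambda)\le C\mathcal L_1(2\lambda)$. Hence
$$\|\sigma_b\|^2=t^{n+o(1)},\qquad\|\sigma_b\|_{L^1}\le C\|\sigma_b\|^2,\qquad\int K|\sigma_b|^2dV\le Ct\|\sigma_b\|^2. \tag{15}$$

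**Proposition 13.** *We have $\|\sigma_b-P_t\sigma_b\|=o(\|\sigma_b\|)$.*

*Proof.* Let $\varphi\in C_c^\infty(U^\circ)$ be real. The Hamiltonian vector field of $\varphi\circ f$ is vertical and invariant, with $g_F$-norm $|d\varphi|$. So $\operatorname{Av}|d(\varphi\circ f)|_{g_t}^2=t|d\varphi|^2$. By the definition of $\gamma_t$,
$$\operatorname{Av}|\iota_{\tilde Z}\omega|^2_{g_t}=\operatorname{Av}|\tilde Z|_{g_t}^2=t^{-1}|\xi|^2+\gamma_t(Z,IZ).$$
The Riemannian Laplacian of $K$ for $g_B$ is $2n$. Completing the square therefore gives
$$\|\nabla(\varphi e)\|^2-2n\|\varphi e\|^2=\int\Big(t\,|d\varphi+t^{-1}\varphi\,dK|^2+\frac{|\xi|^2-|dK|^2}{t}\varphi^2+\gamma_t(Z,IZ)\,\varphi^2\Big)f_*dV .$$

Take $\varphi=\zeta_j\rho e^{-K/t}$ and let $j\to\infty$. By (14), the first term is $O(e^{-c/t})$. By (10) and (15), the second is $o(\|\sigma_b\|^2)$. Since $|Z|^2e^{-K/t}\le Ct$, Lemma 12 bounds the third by
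$$Ct^2\,\mathcal L_{\gamma_t/t}(1/t)\le t^{n+1-o(1)}=o(\|\sigma_b\|^2).$$
Now apply (1) and pass to the limit in $L^2$. ∎

## 7. There are no other states

In this section $b\in B$ is again arbitrary.

**Proposition 14.** *Let $t\to0$ along a sequence. Let $s=s_t\in\mathcal H_t$ satisfy $\sup|s|\le1$, and let $p=p_t\in M$ satisfy $f(p)\to b$. Then, along a subsequence,*
$$|s(p)|=\exp\Big(-(1+o(1))\frac{K_b(f(p))}{t}\Big)\sup_{F_b}|s|+O(t^{1/4}).$$

*Proof.* Enlarge $N_0$ in Proposition 7 so that $aN_0\ge2$. Then $K$ varies by $O(t^2)$ over distances $t^{N_0}$.

**Step 1: only one Fourier mode matters.** Call $\xi'\in H^1(F_x,\mathbb R)$ a *frequency* if the holonomy of $\nabla$ on $F_x$ is $\exp(i\oint\xi')$. Each frequency has a unit section $e_{\xi'}$ with $\nabla e_{\xi'}=-i\xi'e_{\xi'}$ along the fibre. These sections form an orthonormal basis of $L^2(F_x,L)$ for the Haar probability measure.

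Write $s=\sum s_{\xi'}e_{\xi'}$, and let $X_j$ be an invariant $g_F$-orthonormal frame. By (2),
$$\sum_{\xi'}|\xi'|^2|s_{\xi'}|^2=\sum_j\operatorname{Av}|\nabla_{X_j}s|^2\le C\sum_j\operatorname{Av}|X_j|^2_{g_t}\le Ct. \tag{16}$$

The class $\xi(x)$ is a frequency exactly when $\nabla^0$ is trivial on $F_x$. This condition does not depend on $x\in U^\circ$. Put $\hat s(x)=s_{\xi(x)}$ if it holds, and $\hat s=0$ otherwise.

In a chart of Lemma 9, call a sequence $z=z_t$ *admissible* if $z\to0$ and $\ell(z)=O(\log(1/t))$. We claim that for such a sequence, with $x=\pi(z)$,
$$|s(p')|=|\hat s(x)|+O(t^{1/4})\qquad\text{whenever }\operatorname{dist}(f(p'),x)\le t^{N_0}. \tag{17}$$

Let $\xi'$ be a frequency at $x$ with $|\xi'|\le t^{1/4}$. By (H1), its periods on the flat basis tend to $0$. By Lemma 9, so do those of $\xi$. The periods of $\xi'-\xi$ lie in fixed cosets of $2\pi\mathbb Z$, determined by the holonomy of $\nabla^0$. So $\xi'=\xi$ for small $t$.

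By (16), all other modes have total $L^2$ norm $O(t^{1/4})$. By (2) and Proposition 7, $|s|=|s(p')|+O(t^{1/3})$ on $F_x$. This proves (17).

If $\xi$ is not a frequency, then (17) at $z=(t^{N_0+1},\dots,t^{N_0+1})$ gives $\sup_{F_b}|s|=O(t^{1/4})$.

**Step 2: a good starting point.** Let $h$ be as in Proposition 10. By Skoda's estimate, there is a point $x$ within $t^{N_0}/2$ of $f(p)$ with
$$u_t(x)\ge-C\log(1/t),\qquad\log|h(x)|\ge-C\log(1/t).$$
Lift $x$ to $Y$ and pass to a subsequence converging to a point of $\pi^{-1}(b)$. In the chart centred there, the lifts $z$ are admissible.

If $\xi$ is not a frequency, Step 1 finishes the proof. If $K(x)\ge t^{1/2}$, then (10), (16) and (17) give $|s(p)|=O(t^{1/4})$, and again we are done.

So assume that $\xi$ is a frequency and $K(x)<t^{1/2}$. By Proposition 10 and (12), after relabelling we have $k_1>0$ and $|z_1|\le t^c$.

**Step 3: a path to $b$ with small defect.** For $0\le\lambda\le1$, consider the spiral
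$$x(\tau)=\pi\big(z_1e^{-(1+i\lambda)\tau},z_2,\dots,z_n\big),\qquad\tau_0=t^{N_0+1}\le\tau\le\tau_1=(N_0+1)\log(1/t).$$
All its points come from admissible sequences. It starts within $t^{N_0}$ of $f(p)$ and ends within $t^{N_0}$ of $b$.

Restrict $u_t\circ\pi$ to the unit disc on which $z_2,\dots,z_n$ are fixed. After adding a bounded local potential, it is subharmonic and at most $C$. Its value at $z_1$ is at least $-C\log(1/t)$. By Jensen's formula and (6), the disc of radius $1/2$ has $\gamma_t$-area $O(t\log(1/t))$.

Pull $\gamma_t$ back to the triangle $\{(1+i\lambda)\tau\}\subset\mathbb C$, and write it as $\varrho^2\,\tau\,d\tau\,d\lambda$. The triangle covers each point of the disc $O(\log(1/t))$ times. By Cauchy–Schwarz,
$$\int_0^1\!\!\int_{\tau_0}^{\tau_1}\varrho\,d\tau\,d\lambda\le\Big(\iint\varrho^2\tau\,d\tau\,d\lambda\Big)^{1/2}\Big(\log\frac{\tau_1}{\tau_0}\Big)^{1/2}\le Ct^{1/2}\log^{3/2}(1/t).$$
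So we can fix a spiral whose $\gamma_t$-length is at most $t^{1/3}$.

**Step 4: the Witten equation.** Put $v=dx/d\tau$. Choose the sections $e_\xi$ smoothly along the spiral. By (∗), we can adjust their phases so that $\nabla_{\tilde v}e_\xi=0$. Horizontal transport preserves Haar measure, and $s$ is $J_t$-holomorphic. Hence
$$\frac{d\hat s}{d\tau}=\operatorname{Av}\langle\nabla_{\tilde v}s,e_\xi\rangle=-i\operatorname{Av}\langle\nabla_{J_t\tilde v}s,e_\xi\rangle .$$
Replace $J_t\tilde v$ by the field $w$ of Lemma 3. We have $\operatorname{Av}\langle\nabla_ws,e_\xi\rangle=-i\xi(w)\hat s$ and $\xi(w)=t^{-1}\langle\xi,\Phi(v)\rangle$. So Lemma 3 and (2) give
$$\Big|\frac{d\hat s}{d\tau}+t^{-1}\langle\xi,\Phi(v)\rangle\,\hat s\Big|\le C\gamma_t(v,Iv)^{1/2}. \tag{18}$$

By (11) and (H2), uniformly along the spiral,
$$d\nu/d\tau=-k_1(1+i\lambda)\nu+o(|\nu|).$$
By (8) and Proposition 10, it follows that $|v|=O(K^{1/2})$ and $dK/d\tau=-(2k_1+o(1))K$. So (10) gives
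$$\langle\xi,\Phi(v)\rangle=(1+o(1))\,dK/d\tau<0 .$$
The integrating factor $\exp\big(t^{-1}\int_{\tau_0}^\tau\langle\xi,\Phi(v)\rangle\big)$ is therefore at most $1$. Integrating (18), we obtain
$$|\hat s(x(\tau_0))|=\exp\Big(-(1+o(1))\frac{K(x(\tau_0))-K(x(\tau_1))}{t}\Big)|\hat s(x(\tau_1))|+O(t^{1/3}).$$
Here $K(x(\tau_0))=K(f(p))+O(t^2)$ and $K(x(\tau_1))=O(t^2)$. Applying (17) at both ends completes the proof. ∎

## 8. Proof of Theorem 1

**Parts (a) and (b).** Take finitely many distinct points of $BS$, and choose their cutoffs with disjoint supports. By Proposition 13, the sections $P_t\sigma_b/\|\sigma_b\|$ are asymptotically orthonormal. Thus $\#BS\le\chi(L)$, and $BS$ is finite.

Now take any sequence $t\to0$ and sections $s\in\mathcal H_t$ with $\sup|s|=|s(p)|=1$. Pass to a subsequence with $f(p)\to b$. Proposition 14 gives $\sup_{F_b}|s|\to1$. Lemma 8 then shows that $b\in BS$ and $|(R_ts)_b|\to1$. Therefore, uniformly in $s\in\mathcal H_t$,
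$$\sup_M|s|\le(1+o(1))\max_{b\in BS}|(R_ts)_b|. \tag{19}$$
So $R_t$ is injective for small $t$. This proves (a), and shows that $R_t$ is an isomorphism for small $t$.

By the analytic implicit function theorem for the Monge–Ampère equation, $\eta_t$ depends real-analytically on $t$ in a neighbourhood of $(0,1]$, with values in any Hölder space. The space $\mathcal H_t$ is the eigenspace of $\nabla^*\nabla$ for the eigenvalue $2n$, which is isolated by (1). So it has local analytic frames, and in these frames $\det R_t$ is analytic. It does not vanish near $t=0$, so it has finitely many zeros in $(0,1]$. This proves (b).

**Part (c).** The properties of $K_b$ are Lemma 9 and Proposition 10. By (19), $\sup|\theta_b^t|\le1+o(1)$. By Lemma 8, $\theta_b^t=e_b+O(t^{1/3})$ on $F_b$, and $\theta_b^t=O(t^{1/3})$ on every other fixed fibre.

Apply Proposition 14 to arbitrary sequences of points. By compactness of $B$, this gives the uniform Gaussian asymptotics. It also gives $|\theta_b^t|\le t^{1/5}$ outside any fixed neighbourhood of $F_b$, for small $t$.

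Put $\hat\sigma_b=\sigma_b/\|\sigma_b\|$. The Gaussian asymptotics and (15) give
$$\|\theta_b^t\|\ge\int|\theta_b^t||\hat\sigma_b|\,dV\ge(1-o(1))\|\sigma_b\|=t^{n/2+o(1)}.$$
For $b'\ne b$ in $BS$, (15) gives
$$|\langle\theta_b^t,\hat\sigma_{b'}\rangle_{L^2}|\le t^{1/5}\|\hat\sigma_{b'}\|_{L^1}\le t^{n/2+1/5+o(1)}=o(\|\theta_b^t\|).$$
The sections $P_t\hat\sigma_{b'}$ form an asymptotically orthonormal basis of $\mathcal H_t$. Hence $\theta_b^t/\|\theta_b^t\|$ differs from a unit multiple of $\hat\sigma_b$ by $o(1)$ in $L^2$. The $\hat\sigma_b$ are orthonormal, and by (15) they concentrate over $b$. This proves the remaining assertions. ∎

**Remark.** The proof of (19) works with any probability measure on $F_b$. In particular, for small $t$, evaluation at one arbitrary point $p_b$ of each Bohr–Sommerfeld fibre is an isomorphism $\mathcal H_t\to\bigoplus_{b\in BS}L_{p_b}$.

## References

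* [A] J. E. Andersen, *Geometric quantization of symplectic manifolds with respect to reducible non-negative polarizations*, Comm. Math. Phys. 183 (1997).
* [BFMN] T. Baier, C. Florentino, J. Mourão, J. Nunes, *Toric Kähler metrics seen from infinity, quantization and compact tropical amoebas*, J. Differential Geom. 89 (2011).
* [BL] H. Blum, Y. Liu, *Valuative independence for Calabi–Yau varieties*, arXiv:2604.27890.
* [BMN] T. Baier, J. Mourão, J. Nunes, *Quantization of abelian varieties: distributional sections and the transition from Kähler to real polarizations*, J. Funct. Anal. 258 (2010).
* [BPU] D. Borthwick, T. Paul, A. Uribe, *Legendrian distributions with applications to relative Poincaré series*, Invent. Math. 122 (1995).
* [Ca] F. Campana, *Local projectivity of Lagrangian fibrations on hyperkähler manifolds*, arXiv:1712.01902.
* [CM] R. Cluckers, D. Miller, *Stability under integration of sums of products of real globally subanalytic functions and their logarithms*, Duke Math. J. 156 (2011).
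* [CS] K. Chan, Y.-H. Suen, *Geometric quantization via SYZ transforms*, arXiv:1808.07305.
* [De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.
* [DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).
* [EGL] G. Ellingsrud, L. Göttsche, M. Lehn, *On the cobordism class of the Hilbert scheme of a surface*, J. Algebraic Geom. 10 (2001).
* [EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.
* [Fr] D. Freed, *Special Kähler manifolds*, Comm. Math. Phys. 203 (1999).
* [GHS] M. Gross, P. Hacking, B. Siebert, *Theta functions on varieties with effective anti-canonical class*, arXiv:1601.07081.
* [GTZ] M. Gross, V. Tosatti, Y. Zhang, *Collapsing of abelian fibered Calabi–Yau manifolds*, Duke Math. J. 162 (2013).
* [GW] M. Gross, P. M. H. Wilson, *Large complex structure limits of K3 surfaces*, J. Differential Geom. 55 (2000).
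* [GZ] V. Guedj, A. Zeriahi, *Degenerate Complex Monge–Ampère Equations*, EMS, 2017.
* [Ha] K. Hattori, *Spectral convergence in geometric quantization on K3 surfaces*, arXiv:2011.11833.
* [HM] D. Huybrechts, M. Mauri, *Lagrangian fibrations*, arXiv:2108.10193.
* [HY] K. Hattori, M. Yamashita, *Spectral convergence in geometric quantization: the case of non-singular Lagrangian fibrations*, arXiv:1912.07994.
* [Li] Y. Li, *On collapsing Calabi–Yau fibrations*, J. Differential Geom. 117 (2021).
* [O] OpenAI, *Projective-space bases of Lagrangian fibrations*, preprint, 2026.
* [PS] Y. Peterzil, S. Starchenko, *Definability of restricted theta functions and families of abelian varieties*, Duke Math. J. 162 (2013).
* [Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).
* [To] V. Tosatti, *Limits of Calabi–Yau metrics when the Kähler class degenerates*, J. Eur. Math. Soc. 11 (2009).
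* [Ty] A. Tyurin, *Geometric quantization and mirror symmetry*, arXiv:math/9902027.
* [Yo] T. Yoshida, *Adiabatic limit, theta function, and geometric quantization*, arXiv:1904.04076.
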